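\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\ZZ{\mathbb Z}
\newcommand\FF{\mathbb F}
\newcommand\mm{\mathfrak m}
\newcommand\ft{\mathfrak t}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}

\title[The number of modules over a two-dimensional torus]
{Asymptotic determination of the number of modules of dimension $n$ over a two-dimensional torus}
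\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite field $\FF_q$ we prove that the number of isomorphism classes of $n$-dimensional modules over $\FF_q[x^{\pm1},y^{\pm1}]$ is
\[
\bigl(1+O(q^{-\varepsilon n})\bigr)\;q^{3+n^2/15}\;\vartheta_n(q^{-1})\prod_{i\ge2}(1-q^{-i})^{-3},
\]
where $\vartheta_n$ is a weight one theta series of discriminant $-15$ which depends only on $n$ modulo $15$. Almost all of these modules have three radical layers, with dimensions close to the ratio $4:7:4$. The formula comes from a mass formula valid for every three-dimensional regular local ring with finite residue field. As applications we obtain asymptotic formulas for the numbers of conjugacy classes of $\GL_n(\ZZ/p^2\ZZ)$, of commuting triples of matrices over $\FF_q$, and of $\ZZ[x]$-modules of order $p^n$.
\end{abstract}

\maketitle

\section{Introduction}

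Fix a finite field $\FF_q$ and let $\Lambda=\FF_q[x^{\pm1},y^{\pm1}]$. Kassel and Reutenauer \cite{KR1,KR2} showed that the number $C_n(q)$ of ideals of codimension $n$ in $\Lambda$ is a monic polynomial of degree $2n$ in $q$, and they found all its coefficients. An ideal is the same thing as an isomorphism class of cyclic modules. Let $I_n(q)$ be the number of isomorphism classes of \emph{all} $\Lambda$-modules of dimension $n$. Equivalently, $I_n(q)$ is the number of conjugacy classes of commuting pairs in $\GL_n(\FF_q)$. The following is known about this number and its analogue for $\FF_q[x,y]$.

\begin{itemize}
\item[(i)] The classification of the modules is a wild problem \cite{GP}.

\item[(ii)] If each module $M$ is given the weight $1/\#\Aut M$, the count has a product formula, due to Feit and Fine \cite{FF}. Its asymptotics are worked out in \cite{BCFH}.

\item[(iii)] The unweighted count for $\FF_q[x,y]$ was computed for $n\le4$ in \cite{PSS,Sh}; see \cite{MSV} for $n=5$. The general problem is equivalent to counting commuting triples of matrices. Huang \cite[Introduction]{Hu} regards even its asymptotic form as beyond existing methods.

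\item[(iv)] Guralnick \cite{Gu} used block triangular matrices to show that the variety of commuting triples has dimension greater than $n^2+2n$ when $n\ge32$. Thus $I_n(q)$ can be much larger than $C_n(q)$. For tuples of at least seven matrices the dimension is computed in \cite{LNS}. Dimensions describe the limit $q\to\infty$. For fixed $q$, the point estimates obtained from them through B\'ezout's theorem lose a factor $e^{O(n^2)}$.
\end{itemize}

We shall give an asymptotic formula for $I_n(q)$ as $n\to\infty$, valid for every $q$. Put
\[
Q(a,b,c)=2ab+2bc-ac-a^2-b^2-c^2
\]
and
\begin{equation}\label{def-Phi}
\Theta_n(q)=\sum_{\substack{(a,b,c)\in\ZZ^3\\ a+b+c=n}}q^{Q(a,b,c)},
\qquad
\Phi_n(q)=\Theta_n(q)\prod_{i\ge1}(1-q^{-i})^{-3}.
\end{equation}
If $a+b+c=n$ and $(X,Y)=(a-4n/15,\,c-4n/15)$, then
\begin{equation}\label{eq-Q}
Q(a,b,c)=\frac{n^2}{15}-(4X^2+7XY+4Y^2).
\end{equation}
Hence $\Theta_n(q)=q^{n^2/15}\vartheta_n(q^{-1})$, where $\vartheta_n(t)=\sum t^{4X^2+7XY+4Y^2}$ is a theta series of a positive definite binary form of discriminant $-15$. It depends only on $\pm n$ modulo $15$; see Table~\ref{table}.

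Throughout the article, $\varepsilon>0$ and $n_0$ denote absolute constants, and all implied constants are absolute. In particular none of them depends on $q$. Here is the first main result.

\begin{theorem}\label{th-torus}
For all prime powers $q$ and all $n\ge n_0$,
\[
I_n(q)=(q-1)^3\,\Phi_n(q)\,\bigl(1+O(q^{-\varepsilon n})\bigr).
\]
\end{theorem}

This is deduced from a local statement in one more variable. The \emph{mass} of a set of isomorphism classes of finite modules is the sum over this set of the numbers $w(M)=1/\#\Aut M$.

\begin{theorem}\label{th-local}
Let $R$ be a regular local ring of dimension three with residue field $\FF_q$, and let $Z_n$ be the mass of the $R$-modules of length $n$. Then $Z_n\le q^{n^2/15+O(1)}$ for all $n$, and for $n\ge n_0$,
\[
Z_n=\Phi_n(q)\,\bigl(1+O(q^{-\varepsilon n})\bigr).
\]
\end{theorem}

The ring $R$ need not contain a field. The third result interprets the individual terms of the theta series.

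\begin{theorem}\label{th-layers}
Let $n\ge n_0$. All but a proportion $O(q^{-\varepsilon n})$ of the isomorphism classes of $n$-dimensional $\Lambda$-modules $M$ satisfy $\rad^3M=0$. If $a+b+c=n$, the proportion of classes whose radical layers have dimensions $a,b,c$ is
\[
q^{Q(a,b,c)}/\Theta_n(q)+O(q^{-\varepsilon n}).
\]
\end{theorem}

\begin{rem}
The main task is to bound the number of modules with many layers. We compare the mass in length $n$ with the masses in nearby lengths by adding or removing a submodule of bounded length. This plan is modelled on the enumeration of partial orders by Kleitman and Rothschild \cite{KlR}, where the typical object also has three layers. The comparison rests on Riedtmann's formula from the theory of Hall algebras \cite{Ri}. It imposes conditions on the linear part of a minimal free resolution, and we show that these conditions force the ratio $4:7:4$.
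\end{rem}

\begin{table}[ht]
\caption{\emph{The series $\vartheta_n(t)=t^{e_n}\bigl(p_n(t)+O(t^4)\bigr)$}}\label{table}
\renewcommand\arraystretch{1.2}
\[
\begin{array}{|c|c|l||c|c|l|}
\hline
n\bmod15&e_n&p_n(t)&n\bmod15&e_n&p_n(t)\\
\hline\hline
0&0&1+2t&\pm4&1/15&1+2t+2t^3\\
\pm1&16/15&3+2t+2t^2&\pm5&2/3&2+t+4t^2\\
\pm2&4/15&2+2t^2+t^3&\pm6&2/5&2+3t^2+2t^3\\
\pm3&3/5&1+4t+2t^3&\pm7&4/15&1+2t+2t^2\\
\hline
\end{array}
\]
\end{table}

Section~\ref{sec-appl} applies Theorem~\ref{th-local} to conjugacy classes and to commuting matrices. The three theorems are proved in Section~\ref{sec-proofs}. Section~\ref{sec-growth} discusses the leading terms and what remains open. Two auxiliary lemmas are proved in Appendix~\ref{app}.

\section{Conjugacy classes over rings of length two}\label{sec-appl}

We first pass from local rings to affine rings.

\begin{prop}\label{prop-global}
Let $B$ be obtained from $\FF_q[x,y,z]$ by inverting some (possibly none) of the variables, or let $q$ be prime and $B=\ZZ[x,z^{\pm1}]$. Let $N$ be the number of maximal ideals of $B$ with residue field $\FF_q$. For $n\ge n_0$, the $B$-modules with $q^n$ elements have mass
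\[
N\,\Phi_n(q)\,\bigl(1+O(q^{-\varepsilon n})\bigr).
\]
Those which are not supported at a single one of these $N$ ideals carry a proportion $O(q^{-\varepsilon n})$ of this mass.
\end{prop}

\begin{proof}
A finite module is the direct sum of its localizations, and $w$ is multiplicative for this decomposition. The local rings of $B$ at maximal ideals are regular of dimension three. By Theorem~\ref{th-local}, the modules supported at a single ideal of degree one give the main term.

For any other module, set aside a summand of largest length $n-m$ among those at ideals of degree one, with $m=n$ if there is none. Then $m\ge1$. The remaining summands have degrees $d_i$ and lengths $j_i\le n/2$, with $\sum d_ij_i=m$. There are at most $q^{3m+3}$ choices for the supports and the lengths, since affine $3$-space has $q^{3m}$ effective zero-cycles of degree $m$. By Theorem~\ref{th-local}, the contribution of a given $m$ is at most $q$ to the power
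\[
\frac{(n-m)^2}{15}+\sum_i\frac{d_ij_i^2}{15}+O(m)\le\frac{n^2}{15}-\frac{mn}{30}+O(m).
\]
Now sum over $m\ge1$, and use $N\ge1$ and $\Phi_n(q)\ge q^{n^2/15-O(1)}$.
\end{proof}

Let $S$ be a commutative ring and $M$ a finite $S$-module. An $S[z^{\pm1}]$-structure on $M$ is an element of $\Aut M$. The class equation of this group gives
\begin{equation}\label{eq-unweight}
\sum_{M'}w(M')=1,
\end{equation}
where $M'$ runs over the classes of $S[z^{\pm1}]$-modules which are isomorphic to $M$ over $S$.

\begin{theorem}\label{th-appl}
Let $\mathfrak o$ be a local principal ideal ring of length two with residue field $\FF_q$, for instance $\ZZ/p^2\ZZ$ with $q=p$. For $n\ge n_0$, the following hold with relative error $O(q^{-\varepsilon n})$.

(a) The group $\GL_n(\mathfrak o)$ has $q(q-1)^2\,\Phi_n(q)$ conjugacy classes.

(b) There are $q^2(q-1)\,\Phi_n(q)$ similarity classes of $n\times n$ matrices over $\mathfrak o$, and as many classes of $n$-dimensional $\FF_q[x,y]$-modules.

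(c) There are $q^3\,\Phi_n(q)\cdot\#\GL_n(\FF_q)$ commuting triples of $n\times n$ matrices over $\FF_q$.

(d) For $q$ prime, there are $q(q-1)\,\Phi_n(q)$ classes of $\ZZ[x]$-modules of order $q^n$.
\end{theorem}

\begin{proof}
By Jambor and Plesken \cite{JP} (see \cite[Remark 1.1]{PSS}), the number of similarity classes over $\mathfrak o$ above the class of a matrix $X$ over $\FF_q$ equals the number of orbits of the centralizer of $X$ in $\GL_n(\FF_q)$ on the matrices commuting with $X$. So the numbers in (a) and (b) count the classes of $n$-dimensional modules over $\FF_q[x^{\pm1},y]$ and $\FF_q[x,y]$ respectively. Parts (a), (b) and (d) now follow from \eqref{eq-unweight} and Proposition~\ref{prop-global}. For (c) take $B=\FF_q[x,y,z]$.
\end{proof}

\section{Proofs}\label{sec-proofs}

We begin with Theorem~\ref{th-local}, which occupies Sections \ref{ssec-prelim}--\ref{ssec-local}.

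\subsection{Linear parts of resolutions}\label{ssec-prelim}

Let $\mm$ be the maximal ideal of $R$ and $k=R/\mm$. The modules called $K,M,N$ have finite length. We write $|M|$ for the length, $\hom$ and $\ext^i$ for the lengths of $\Hom$ and $\Ext^i$, and $M^\vee$ for the Matlis dual. We use the following standard facts (see \cite{BH}).

The dual of a minimal free resolution of $M$ is a minimal free resolution of $M^\vee$. Consequently $\ext^i(M,K)=\ext^{3-i}(K,M)$. By d\'evissage to $M=K=k$ we also have $\sum_i(-1)^i\ext^i(M,K)=0$. We may therefore define
\begin{equation}\label{def-h}
\begin{aligned}
h(K,M)&=\ext^1(M,K)-\hom(M,K)-\hom(K,M)\\
&=\ext^1(K,M)-2\hom(K,M).
\end{aligned}
\end{equation}

Let $F_\bullet$ be a minimal resolution of $M$. Put $T_i=\Tor_i(M,k)$ and $b_i=\dim T_i$, and write $g=b_0$, $s=b_3$. An element $v$ of
\[
V=(\mm/\mm^2)^*=\Ext^1(k,k)
\]
induces maps $D_i(v)\colon T_i\to T_{i-1}$, obtained by applying $v$ to the entries of the differentials of $F_\bullet$. The space $T_i$ is also the Koszul homology $H_i(x,y,z;M)$ for any generators $x,y,z$ of $\mm$. In this description $D_i(v)$ is contraction with $v$, up to sign, and $T_3=\soc M$. Passing to $M^\vee$ replaces $D_i(v)$ by the transpose of $D_{4-i}(v)$.

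For a subspace $P\subset V$ set
\[
r_i(P)=\dim\sum_{v\in P}\im D_i(v),\qquad
r_i'(P)=\operatorname{codim}\bigcap_{v\in P}\ker D_i(v).
\]
Let $\mathfrak a_P\subset\mm$ be the preimage of $P^\perp\subset\mm/\mm^2$. Put $K_P=R/\mathfrak a_P$, and let $N_P\subset M$ be the submodule killed by $\mathfrak a_P$. The $K_P$ are the non-zero cyclic modules killed by $\mm^2$. When $P$ is the line spanned by $v$, we write $v$ in place of $P$. Then $r_i(v)=r_i'(v)=\rk D_i(v)$ and $K_v\cong K_v^\vee$.

The differentials of $\Hom(F_\bullet,K_P)$ have images of length $r_i(P)$, and those of $\Hom(F_\bullet,K_P^\vee)$ have images of length $r'_i(P)$. Hence
\begin{equation}\label{eq-hP}
\begin{aligned}
h(K_P,M)&=(b_1-g-s)|K_P|-r_2(P)+r_3(P),\\
h(K_P^\vee,M)&=(b_1-g-s)|K_P|-r'_2(P)+r'_3(P).
\end{aligned}
\end{equation}
Moreover $\hom(K_P^\vee,M)=s|K_P|-r_3'(P)$, and the non-injective maps form a submodule of length $s\dim P$. So $K_P^\vee$ embeds in $M$ if and only if $r_3'(P)<s$.

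Applying $\Hom(-,M)$ to $0\to\mm/\mm^2\to R/\mm^2\to k\to0$ gives an exact sequence
\begin{equation}\label{eq-soc2}
0\to N_V/\soc M\to V\otimes T_3\to T_2,
\end{equation}
whose last map is $v\otimes u\mapsto D_3(v)u$. The quotient $N_P/\soc M$ is the part of the kernel lying in $P\otimes T_3$. In particular
\[
N_v/\soc M=v\otimes\Pi_v,\qquad\text{where }\Pi_v=\ker D_3(v).
\]
With $\beta=r_1'(V)$ and $\beta^*=r_3(V)$ we have
\[
|M/\mm^2M|=4g-\beta,\qquad|N_V|=4s-\beta^*.
\]

For an ideal $J\subset\mm$, let $\Omega_J$ be the image of $\Tor_1(M,R/J)$ in $T_1$. The image of $\Ext^1(M,K_P)$ in $\Ext^1(M,k)=T_1^*$ has codimension $r_2(P)$. Let $\theta(P,J)=\theta_M(P,J)$ be the rank of the pairing between these two images. Then
\begin{equation}\label{eq-theta}
\theta(P,J)\ge\dim\Omega_J-r_2(P).
\end{equation}
We shall use two kinds of ideals. First, $\Omega_{\mm^2}=\bigcap_v\ker D_1(v)$ has dimension $b_1-\beta$. Second, fix a set $\mathcal L\subset\mm$ of representatives of the non-zero classes of $\mm/\mm^2$. For $x\in\mathcal L$ let $M[x]$ be the kernel of $x$ on $M$. Let $\kappa_x\colon M[x]\to T_1=H_1(x,y,z;M)$ send $u$ to the class of the cycle $(u,0,0)$. Comparing the resolution of $R/(x^i)$ with the Koszul complex gives
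\begin{equation}\label{eq-Omega}
\Omega_{(x^i)}=\kappa_x\bigl(M[x]\cap x^{i-1}M\bigr)\qquad(i\ge1).
\end{equation}

\subsection{Balanced modules}

Call a module \emph{small} if its length is at most $20$. There are $q^{O(1)}$ classes of small modules. Let $\mu$ and $L\ge1$ be real numbers.

\begin{definition}\label{def-bal}
A module is $(\mu,L)$-balanced if the following conditions on $M$ hold both for it and for its dual.
\begin{itemize}
\item[(B1)] $h(K,M)\le\mu|K|+L$ for every small $K$.
\item[(B2)] $h(K,M)\ge\mu|K|-L$ for every small $K$ which embeds in $M$.
\item[(B3)] Let $P\subset V$, and let $J$ be $\mm^2$ or $(x^i)$ with $x\in\mathcal L$, $i\ge1$. If $\theta(P,J)\ge L$, then every submodule of $M$ isomorphic to $K_P$ lies in $JM$.
\item[(B4)] Let $v\in V$ be non-zero. Suppose that $\soc M\subset\mm M$ and that $v=\varphi\circ\iota$ for some $\iota\in\Hom(k,\mm M)$ and $\varphi\in\Ext^1(\mm M,k)$. Then the composite
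\[
\Ext^1(M,k)\xrightarrow{\;v\;}\Ext^2(M,k)\longrightarrow\Ext^2(\mm M,k)
\]
has rank less than $L$.
\end{itemize}
\end{definition}

\begin{prop}\label{prop-bal}
For $n\ge20$, the modules of length $n$ which are not $(\mu,L)$-balanced have mass at most
\[
n\,q^{-L+O(1)}\max_{|j|\le20}q^{-j\mu}Z_{n+j}.
\]
\end{prop}

\begin{proof}
Fix a small module $K$. An element $\xi\in\Ext^1(N,K)$ defines an injection $\iota_\xi\colon K\to M_\xi$ with cokernel $N$, and the automorphism group of the extension is $\Hom(N,K)$. Counting exact sequences in two ways gives Riedtmann's formula: for any isomorphism invariant property $\mathcal P$ of injections of $K$,
\begin{equation}\label{eq-Ried}
\sum_{|M|=n}w(M)\,\#\{\iota\colon K\hookrightarrow M\text{ with }\mathcal P\}
=\sum_{|N|=n-|K|}\frac{w(N)}{q^{\hom(N,K)}}\,\#\{\xi:\iota_\xi\text{ has }\mathcal P\}.
\end{equation}
The same formula holds with invariant weights on the injections. By the long exact sequences, $\hom(K,M_\xi)=\hom(K,N)+O(1)$ and $h(K,M_\xi)=h(K,N)+O(1)$. With the weight $q^{-\hom(K,M)}$ we obtain
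\begin{equation}\label{eq-switch}
\sum_{|M|=n}w(M)\Pr_\iota(\iota\text{ is injective and has }\mathcal P)
=q^{O(1)}\sum_{|N|=n-|K|}w(N)\,q^{h(K,N)}\Pr_\xi(\iota_\xi\text{ has }\mathcal P),
\end{equation}
where $\iota\in\Hom(K,M)$ and $\xi\in\Ext^1(N,K)$ are uniformly distributed. In particular,
\begin{equation}\label{eq-total}
\sum_{|N|=n-|K|}w(N)\,q^{h(K,N)}\le q^{O(1)}Z_n .
\end{equation}

Suppose $\iota_0\colon K\to M$ is injective, and choose a linear retraction $\pi\colon\soc M\to\soc K$ of its restriction to the socle. The maps $\iota$ with $\pi\iota=\mathrm{id}$ on $\soc K$ are injective, and they form a coset of a subgroup of index $q^{O(1)}$. So a proportion at least $q^{-O(1)}$ of all maps $K\to M$ are injective. If $\iota_0(K)\not\subset JM$, then at most half of this coset lies in the subgroup $\Hom(K,JM)$.

Since duality preserves $w$, it suffices to bound the mass of the modules $M$ violating each condition.

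For (B1), apply \eqref{eq-total} with $n+|K|$ in place of $n$.

For (B2), take for $\mathcal P$ the inequality $h(K,M)<\mu|K|-L$. The right side of \eqref{eq-switch} is then at most $q^{\mu|K|-L+O(1)}Z_{n-|K|}$.

For (B3), take $K=K_P$, and let $\mathcal P$ say that $\theta_M(P,J)\ge L$ and $\iota(K)\not\subset JM$. The pairing defining $\theta$ is natural in the module, and $\Ext^1(N,K)\to\Ext^1(M,K)$ has a cokernel of bounded length. So only modules $N$ with $\theta_N(P,J)\ge L-O(1)$ contribute to \eqref{eq-switch}. If $\xi$ pairs non-trivially with $\Tor_1(N,R/J)$, then the connecting map $\Tor_1(N,R/J)\to K/JK$ is onto, because $K$ is cyclic. In that case $\iota_\xi(K)\subset JM_\xi$. Hence the probability on the right of \eqref{eq-switch} is at most $q^{-L+O(1)}$, and \eqref{eq-total} bounds the mass by $q^{-L+O(1)}Z_n$. By \eqref{eq-Omega}, only exponents $i\le n$ have to be considered.

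For (B4), take $K=k$. Let $\mathcal P$ say that $\soc M\subset\mm M$, that the composite in (B4) has rank at least $L$, and that $v=\varphi\circ\iota$ for some $\varphi$. If one $\iota$ has $\mathcal P$, then a proportion at least $q^{-3}$ do, with the same $\varphi$. The restriction of $\xi$ to $\mm N$ is the extension $0\to k\to\mm M\to\mm N\to0$, so $\mathcal P$ implies $v\circ\xi|_{\mm N}=0$. The map $\xi\mapsto v\circ\xi|_{\mm N}$ has rank at least $L-3$, since $\Ext^1(N,k)\to\Ext^1(M,k)$ has a cokernel of dimension at most $3$. We conclude as for (B3).
\end{proof}

We record one more consequence of \eqref{eq-Ried}. Since $\ext^1(N,k)\le3|N|$, passing from a set of modules of length less than $n$ to the set of all their extensions by $k$ multiplies the mass by at most $q^{3n}$. In particular,
\begin{equation}\label{eq-trivial}
Z_n\le q^{3n^2}.
\end{equation}

\subsection{The shape of a balanced module}

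From now on $X\lesssim Y$ means $X\le Y+O(L)$, and $X\approx Y$ means $X=Y+O(L)$. A \emph{top cycle} of $M$ is a triple $(u_1,u_2,u_3)$ of elements of $M$, not all in $\mm M$, such that
\[
x_iu_j-x_ju_i\in\soc M\qquad(1\le i<j\le3)
\]
for some generators $x_1,x_2,x_3$ of $\mm$.

\begin{lemma}\label{lem-basic}
Let $M\ne0$ be $(\mu,L)$-balanced.

(a) We have $s\approx g$ and $b_1\approx b_2\approx2g+\mu$.

(b) We have $r_2(P)\gtrsim r_3(P)$ and $r_2'(P)\gtrsim r_1'(P)$. If $K_P$ embeds in $M$, then $r_2(P)\approx r_3(P)$. If $r_3'(P)<s$, then $r'_2(P)\approx r'_3(P)$. For all $v\ne0$ we have $r_1(v)\approx r_3(v)$.

(c) Suppose that $\dim P\le1$, that $K_P$ embeds in $M$, and that $P$ vanishes on $x\in\mathcal L$. Then $\dim\kappa_x(N_P)\lesssim r_3(P)$.

(d) We have $r_2'(V)\lesssim b_2-\beta^*$ and $\beta+\beta^*\lesssim2g+\mu$.

(e) If $\soc M\subset\mm M$ and $M$ has a top cycle, then $r_3(v)\approx0$ for some $v\ne0$.
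\end{lemma}

\begin{proof}
(a) Conditions (B1) and (B2) for $K=k$, applied to $M$ and $M^\vee$, give $b_1-g-s\approx\mu\approx b_2-g-s$. Now use $g-b_1+b_2-s=0$.

(b) All assertions but the last follow from \eqref{eq-hP}, (B1) and (B2), applied to $M$ and $M^\vee$. If $r_3(v)<s$, they give $r_1(v)\lesssim r_2(v)\approx r_3(v)$. If $r_3(v)=s$, then $r_1(v)\le g\approx r_3(v)$. The reverse inequality follows by duality.

(c) Let $i$ be the largest integer with $\theta(P,(x^i))\ge L$, or $0$ if there is none. The module $N_P$ is generated by copies of $K_P$, so $N_P\subset M[x]\cap x^iM$ by (B3). By \eqref{eq-Omega}, $\kappa_x(N_P)\subset\Omega_{(x^{i+1})}$. By \eqref{eq-theta} and the choice of $i$, this space has dimension less than $r_2(P)+L\approx r_3(P)$.

(d) If $v,v'$ are independent and vanish on $x\in\mathcal L$, then $D_2(v)D_3(v')$ is a scalar multiple of the restriction of $\kappa_x$ to $\soc M$. If they are dependent, it is zero. Part (c) with $P=0$ therefore gives
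\begin{equation}\label{eq-DD}
\rk D_2(v)D_3(v')\approx0\qquad(v,v'\in V).
\end{equation}
So $\sum_v\im D_3(v)$ has a subspace of dimension $\gtrsim\beta^*$ killed by every $D_2(v)$. This is the first inequality. The second follows because $\beta\lesssim r_2'(V)$.

(e) A top cycle defines a class in $\Ext^1(k,M/\soc M)$ whose image in $\Ext^1(k,k)$ under some map $M/\soc M\to k$ is non-zero. Since $(M/\soc M)^\vee=\mm M^\vee$, the hypotheses of (B4) hold for $M^\vee$ and some $v\neq0$. The first map in (B4) has rank $r_2(v)$. The kernel of the second is the image of $\Ext^2(M^\vee/\mm M^\vee,k)$. As $\Ext^2(k,k)$ is spanned by products of elements of $V$, this image has dimension $\approx0$ by \eqref{eq-DD}. Hence $r_3(v)\lesssim r_2(v)\approx0$.
\end{proof}

The constant $15$ comes from the next proposition.

\begin{prop}\label{prop-shape}
There is an absolute constant $C$ with the following property. Let $M$ be $(\mu,L)$-balanced of length $n\ge1$, where $\mu\ge CL$ and $n\le15\mu/2$. Put $\nu=n/15$. Then
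\[
\mu\approx2\nu,\qquad g\approx s\approx4\nu,\qquad\beta\approx5\nu,\qquad b_1\approx10\nu .
\]
Moreover $\soc M\subset\mm^2M$, the quotient $\mm^2M/\soc M$ has length $\approx0$, and $M$ has no top cycle.
\end{prop}

\begin{proof}
We take $C$ large enough for the inequality $n\gtrsim8\mu$ to be impossible whenever it occurs below. We assume $\beta\lesssim\beta^*$. This holds for one of $M$ and $M^\vee$; the proof will give $\beta\approx\beta^*$, so that it then applies to the other as well.

(a) \emph{(Reduction to a bound on $g$.)}
By Lemma~\ref{lem-basic}(d), $\beta\lesssim g+\mu/2$. If $\dim P\le1$ and $K_P$ embeds in $M$, then $r_2(P)\lesssim g$, so \eqref{eq-theta} gives $\theta(P,\mm^2)\gtrsim\mu/2$. By (B3),
\begin{equation}\label{eq-deep}
\soc M\subset\mm^2M,\qquad N_v\subset\mm^2M\quad(v\ne0).
\end{equation}
Consequently
\begin{equation}\label{eq-n}
\frac{15\mu}2\ge n=4g-\beta+|\mm^2M|\gtrsim3g-\frac\mu2+|\mm^2M|\gtrsim4g-\frac\mu2 .
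\end{equation}
Thus $\tau=2\mu-g$ satisfies $\tau\gtrsim0$. It suffices to prove $\tau\approx0$. Indeed, all inequalities in \eqref{eq-n} are then equalities up to $O(L)$. This gives the numerical assertions, as well as $\beta^*\approx\beta$. A top cycle would give $|N_v|\approx2g$ for some $v$, by Lemma~\ref{lem-basic}(e), contradicting \eqref{eq-deep} and $|\mm^2M|\approx g$.

(b) \emph{(Restriction to a line.)}
For $v\ne0$, choose generators $x,y,z\in\mathcal L$ of $\mm$ with $v(x)=v(y)=0$. Let $\mathcal O$ be the discrete valuation ring $R/(x,y)$, and put
\[
H_i=\Tor_i(M,\mathcal O)=H_i(x,y;M).
\]
The Koszul complex gives $|H_1|=|H_0|+|H_2|\le2n$. The complex $F_\bullet\otimes\mathcal O$ is a direct sum of complexes $z^j\colon\mathcal O\to\mathcal O$ with $j\ge1$. So $H_0$, $H_1$, $H_2$ have $g$, $b_1-g$, $s$ cyclic summands respectively, and exactly $r_{i+1}(v)$ summands of $H_i$ have length one. The same decomposition gives
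\[
h(\mathcal O/z^j,M)=|H_1/z^jH_1|-|H_2/z^jH_2|.
\]
Let $\ell=\ell(v)$ be the largest length of a cyclic summand of $H_0\oplus H_2$. We claim that
\begin{equation}\label{eq-Pi}
\ell(v)\ge2\quad\Longrightarrow\quad\dim\Pi_v\approx g-r_1(v)\gtrsim\tau .
\end{equation}
The first relation is Lemma~\ref{lem-basic}(a),(b), and it shows that the claim is invariant under duality. So we may assume, for the proof of the claim, that $H_2\subset M$ has a summand of length $\ell$. If $\ell\ge16$, then (B2) for $\mathcal O/z^{16}$ gives $16\mu\lesssim|H_1|\le2n$, which is impossible. Otherwise (B2) for $\mathcal O/z^\ell$ gives $\ell\mu\lesssim|H_1|-|H_2|=|H_0|$. Since $z^\ell$ kills $H_0$,
\[
2g-r_1(v)=|H_0/z^2H_0|\ge\frac2\ell\,|H_0|\gtrsim2\mu .
\]
This proves \eqref{eq-Pi}.

(c) \emph{(The case where $\ell(v)\ge2$ for all $v$.)}
Choose $v_1,v_2,v_3,v_4\in V$ with sum zero, any three of which form a basis. Write $\Pi_i=\Pi_{v_i}$. Any three of the $\Pi_i$ have the same intersection $\Pi$. Let $E\subset V\otimes T_3$ be the sum of all the spaces $v\otimes\Pi_v$. By \eqref{eq-deep}, $|\mm^2M|\ge s+\dim E$. The map
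\[
\textstyle\bigoplus_{i=1}^4\Pi_i\to E,\qquad(u_i)\mapsto\sum v_i\otimes u_i,
\]
has the diagonal copy of $\Pi$ as its kernel. Hence
\begin{equation}\label{eq-four}
n\gtrsim5g-\beta+\dim E,\qquad\dim E\ge\sum_i\dim\Pi_i-\dim\Pi\gtrsim4\tau-\dim\Pi .
\end{equation}
If $\Pi\ne0$, then Lemma~\ref{lem-basic}(b) gives $\beta\lesssim r_2'(V)\approx r'_3(V)\approx g-\dim\Pi$. Then $n\gtrsim4g+4\tau=8\mu$, which is impossible. So $\Pi=0$. Since $5g-(g+\mu/2)+4\tau=15\mu/2$, the inequalities \eqref{eq-four} now force
\[
\beta\approx g+\mu/2,\qquad\dim E\approx4\tau,\qquad\dim\Pi_i\approx\tau .
\]

Put $\pi_{ij}=\dim(\Pi_i\cap\Pi_j)$. The vectors $u\in\Pi_{v_1+v_2}$ which satisfy $(v_1+v_2)\otimes u=\sum v_i\otimes u_i$ for some $u_i\in\Pi_i$ form a space of dimension $\gtrsim\tau$. This equation implies $u_1=u_2$, $u_3=u_4$ and $u=u_1-u_3$. So $\pi_{12}+\pi_{34}\gtrsim\tau$. On the other hand $\pi_{12}+\pi_{13}\le\dim\Pi_1\approx\tau$, because $\Pi=0$. Both inequalities hold for every permutation of the indices. Considering the sum $\pi_{12}+\pi_{34}+\pi_{13}+\pi_{24}$, we get $\pi_{12}+\pi_{13}\approx\tau$. Likewise $\pi_{12}+\pi_{14}\approx\pi_{13}+\pi_{14}\approx\tau$. Therefore $\pi_{12}\approx\pi_{13}\approx\tau/2$.

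Suppose that $\pi_{12}$ and $\pi_{13}$ are both non-zero. For $P_j=\langle v_1,v_j\rangle$ with $j=2,3$, Lemma~\ref{lem-basic}(b) gives $r_1'(P_j)\lesssim r'_3(P_j)\approx g-\tau/2$. The common kernels defining $r_1'(P_2)$ and $r_1'(P_3)$ both lie in $\ker D_1(v_1)$. Hence
\[
\beta\le r_1'(P_2)+r_1'(P_3)-r_1(v_1)\lesssim2(g-\tau/2)-(g-\tau)=g,
\]
contradicting $\beta\approx g+\mu/2$. So one of $\pi_{12},\pi_{13}$ vanishes, and $\tau\approx0$.

(d) \emph{(The case where $\ell(v)=1$ for some $v$.)}
Now $r_1(v)=g$ and $r_3(v)=s$. Put $\rho=\beta^*-s\ge0$. The module $H_1$ has length $g+s$ and has $b_1-g$ summands. So
\begin{equation}\label{eq-H1}
|zH_1|\approx g-\mu,\qquad r_2(v)\ge2(b_1-g)-(g+s)\approx2\mu .
\end{equation}
Since $r_2(v)\le r_2'(V)\lesssim b_2-\beta^*$, we obtain
\begin{equation}\label{eq-g}
g\gtrsim\mu+\rho .
\end{equation}

Let $x\in\mathcal L$ be any element with $v(x)=0$, completed to $x,y,z$ as in (b), and put $\bar M=M/xM$. The cokernel of $y$ on $\bar M$ has length $g$, hence so has its kernel. Thus $\soc\bar M$ has dimension at most $g$, and $H_1(y,z;\bar M)$ has length at most $2g$. The sequence $M[x]\xrightarrow{\kappa_x}T_1\to H_1(y,z;\bar M)$ is exact, so $\rk\kappa_x\gtrsim\mu$.

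Suppose that $K_{v'}$ embeds in $M$. By \eqref{eq-theta} and \eqref{eq-Omega}, $\theta(v',(x))\gtrsim\mu-r_3(v')$. So (B3) gives
\begin{equation}\label{eq-inx}
N_{v'}\subset xM\qquad\text{if }r_3(v')\le\mu/2 .
\end{equation}
If $v'(x)=0$, then $N_{v'}$ is a submodule of $M[x]$ of length $2s-r_3(v')$, and its image under $\kappa_x$ has dimension $\lesssim r_3(v')$ by Lemma~\ref{lem-basic}(c). Therefore
\begin{equation}\label{eq-thick}
|M/xM|=|M[x]|\gtrsim2g+\mu-2r_3(v')\qquad\text{if }v'(x)=0 .
\end{equation}
We finish in four steps.

\emph{Step 1: $g\gtrsim3\mu/2$.} By \eqref{eq-g} we may assume $\rho<\mu/2$. Let $P_x,P_y\subset V$ be the planes vanishing on $x$ and on $y$; they meet in the line spanned by $v$. If $K_P$ embeds in $M$ for $P=P_x$ or $P=P_y$, then
\[
2\mu\lesssim r_2(v)\le r_2(P)\approx r_3(P)\le\beta^*\lesssim g+\mu/2,
\]
as required. Suppose that neither embeds. Then $N_{P_x}/\soc M\subset P_x\otimes T_3$ is a linear space of tensors of rank at most one. Its dimension is at least $2s-\beta^*=s-\rho$, which exceeds $2$ by \eqref{eq-g}. All its elements therefore have a common first factor $v_x\in P_x$, and $r_3(v_x)\le\rho$. We obtain $v_y\in P_y$ in the same way. As $\Pi_v=0$, the vectors $v_x,v_y$ are independent. By \eqref{eq-inx}, $xM\cap yM$ contains $N_{v_x}+N_{v_y}$, which has length at least $3s-2\rho$. Now \eqref{eq-thick} and \eqref{eq-g} give
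\[
n=|M/xM|+|M/yM|-g+|xM\cap yM|\gtrsim6(g-\rho)+2\mu\gtrsim8\mu,
\]
which is impossible.

\emph{Step 2: $\beta+\beta^*\approx2g+\mu$.} If $N_V\subset\mm^2M$, then
\[
n\ge(4g-\beta)+(4s-\beta^*)\gtrsim6g-\mu\gtrsim8\mu .
\]
So some submodule isomorphic to some $K_P$ is not contained in $\mm^2M$. By (B3),
\[
L>\theta(P,\mm^2)\ge b_1-\beta-r_2(P)\gtrsim2g+\mu-\beta-\beta^* .
\]
The reverse inequality is Lemma~\ref{lem-basic}(d).

\emph{Step 3: $M$ has no top cycle.} Otherwise $r_3(v')\approx0$ for some $v'\ne0$. Choose $x\in\mathcal L$ with $v(x)=v'(x)=0$. By \eqref{eq-thick}, $|\bar M|\gtrsim2g+\mu$. As $\mm\bar M=y\bar M$, we have $|\bar M/\mm^2\bar M|\le2g$, so $|\mm^2\bar M|\gtrsim\mu$. The kernel of $\mm^2M\to\mm^2\bar M$ contains $N_{v'}$, by \eqref{eq-deep} and \eqref{eq-inx}. Thus $|\mm^2M|\gtrsim2g+\mu$, and \eqref{eq-n} gives $n\gtrsim5g+\mu/2\gtrsim8\mu$.

\emph{Step 4: $g\gtrsim2\mu$.} The module $H_1$ consists of the pairs $(e_1,e_2)\in M^2$ with $xe_1+ye_2=0$, modulo the pairs $(yu,-xu)$. Let $Y\subset H_1$ be the image of $(\soc M)^2$. Since $H_2=\soc M$, the conditions $xu,yu\in\soc M$ are equivalent to $u\in N_V$. Hence $|Y|=2s-|N_V/\soc M|=\rho$.

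The natural map $H_1\to T_1$ has kernel $zH_1$, and its image has dimension $b_1-g$. It sends $Y$ onto $\kappa_x(\soc M)+\kappa_y(\soc M)$, which has dimension $\approx0$. So $|Y\cap zH_1|\approx\rho$.

Let $Y'$ be the preimage of $Y$ under $z\colon H_1\to H_1$, and let $(e_1,e_2)$ represent an element of $Y'$. There is $u\in M$ with $ze_1-yu$ and $ze_2+xu$ in $\soc M$. By Step 3, $(-e_2,e_1,u)$ is not a top cycle, so $e_1,e_2\in\mm M$. Thus the image of $Y'$ in $T_1$ lies in $\bigcap_v\ker D_1(v)$, which has dimension $b_1-\beta$. It follows that $|H_1/Y'|\ge\beta-g$. By \eqref{eq-H1} and Step 2,
\[
g-\mu\approx|zH_1|=|Y\cap zH_1|+|H_1/Y'|\gtrsim\beta+\beta^*-2g\approx\mu .
\]
So $\tau\approx0$ in this case too.
\end{proof}

\subsection{Modules with three layers}

Let $A=\operatorname{gr}R=k[x,y,z]$. Consider a module $N$ with $\mm^3N=0$ and with layers $\mm^iN/\mm^{i+1}N$ of dimensions $a,b,c$. Put $\beta=3a-b$. A surjection $R^a\to N$ gives a presentation
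\[
\operatorname{gr}N=A^a/(U_1,U_2,A_3^a),
\]
where $U_1\subset A_1^a$ has dimension $\beta$, and $U_2\subset A_2^a$ has codimension $c$ and contains $A_1U_1$. Let
\[
\zeta=3\beta-\dim A_1U_1
\]
be the number of linear syzygies of $U_1$. Each pair $(U_1,U_2)$ arises from exactly $q^{\beta c}$ submodules of $(R/\mm^3)^a$. Each $N$ is the quotient by exactly $w(N)\,q^{a(b+c)}\#\GL_a(k)$ submodules. So each pair $(U_1,U_2)$ contributes the mass
\begin{equation}\label{eq-pair}
q^{\beta c-a(b+c)}/\#\GL_a(k).
\end{equation}

Write $\nu=n/15$. Let $\mathcal S_n$ be the set of modules of length $n$ which are killed by $\mm^3$ and satisfy $\zeta=0$, $|a-4\nu|\le\nu/10$ and $|c-4\nu|\le\nu/10$.

\begin{lemma}\label{lem-main}
Let $n$ be large. For $(a,b,c)$ in the above range, the modules of $\mathcal S_n$ with these layer dimensions have mass
\[
\bigl(1+O(q^{-\nu})\bigr)\,q^{Q(a,b,c)}\prod_{i\ge1}(1-q^{-i})^{-3}.
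\]
The mass of $\mathcal S_n$ is $\bigl(1+O(q^{-\nu})\bigr)\Phi_n(q)$.
\end{lemma}

\begin{proof}
We have $\zeta>0$ exactly when some non-zero $(u_1,u_2,u_3)\in(k^a)^3$ has all three vectors $x_iu_j-x_ju_i$ in $U_1$, where $(x_1,x_2,x_3)=(x,y,z)$. These vectors are independent, unless the $u_i$ span a line, in which case they span a plane. Regard $U_1$ as the kernel of a random linear map $A_1^a\to k^b$, which is onto with probability $1-O(q^{b-3a})$. We see that $\zeta>0$ for a proportion $O(q^{3a-3b}+q^{a+3-2b})$ of the subspaces $U_1$.

If $\zeta=0$, then $A_2^a/A_1U_1$ has dimension $3b-3a$. Up to a factor $1+O(q^{-\nu})$, the mass is therefore
\[
\binom{3a}{b}_q\binom{3b-3a}{c}_q\frac{q^{(3a-b)c-a(b+c)}}{\#\GL_a(k)} .
\]
This expression has degree $Q(a,b,c)$ in $q$, and each of $a$, $b$, $c$, $3a-b$, $3b-3a-c$ exceeds $\nu$. The first assertion follows. By \eqref{eq-Q}, the terms of $\Theta_n(q)$ outside the range are negligible, which gives the second.
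\end{proof}

By Proposition~\ref{prop-shape}, a balanced module has at most $O(L)$ composition factors beyond the third layer. We now show that it almost never has any.

\begin{prop}\label{prop-three}
There is an absolute constant $\delta>0$ such that, for large $n$ and any $\mu\ge2n/15$, the $(\mu,\delta n)$-balanced modules of length $n$ outside $\mathcal S_n$ have mass at most $q^{n^2/15-\delta n^2}$.
\end{prop}

The proof uses the following graded $A$-modules $\ft$, which we call \emph{test modules}. Each comes with a number $\lambda(\ft)$.
\begin{itemize}
\item[(i)] $\ft=A/(f)$ for a non-zero quadratic form $f$, with $\lambda(\ft)=15$.
\item[(ii)] $\ft=J_3\oplus A_{\ge4}$ for a subspace $J_3\subset A_3$ of codimension $d$, where $1\le d\le10$, with $\lambda(\ft)=50+2d$.
\end{itemize}

\begin{proof}
Put $L=\delta n$ with $\delta$ small, and let $M$ be balanced of length $n$. Proposition~\ref{prop-shape} applies. If $\mm^3M=0$, then $\soc M=\mm^2M$, and the absence of top cycles means that $\zeta=0$. So $M\in\mathcal S_n$. We may thus assume $\mm^3M\ne0$.

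Put $N=M/\mm^3M$ and $G=\operatorname{gr}N$, and use the notation above. We have $|\mm^3M|\le3|\mm^2M/\soc M|\approx0$, so $(a,b,c)\approx(4\nu,7\nu,4\nu)$. Let
\[
\gamma=\dim U_2/A_1U_1=3b-3a-c+\zeta\approx5\nu+\zeta .
\]
The space $U_2/A_1U_1$ is a quotient of $\Omega_{\mm^2}$, so $\gamma\le b_1-\beta\approx5\nu$. Hence $\gamma\approx5\nu$ and $\zeta\approx0$.

(a) \emph{(Detecting the fourth layer.)}
We claim that for some test module,
\begin{equation}\label{eq-test}
|\ft\otimes_AG|\ge\bigl(\lambda(\ft)-\tfrac14\bigr)\nu .
\end{equation}
Suppose this fails for all test modules of type (i). Then $|fG|\gtrsim\nu/4$ for every non-zero quadratic form $f$. Every $r\in R\setminus\mm^3$ has a multiple of order exactly two, so $|rM^\vee|=|rM|\gtrsim\nu/4$.

The submodule $M'\subset M^\vee$ killed by $\mm^4$ has colength $\approx0$, and it is not killed by $\mm^3$. A random element of $M'$ is killed by $\mm^3$ with probability at most $1/q$. It is killed by some $r\notin\mm^3$ with probability at most $q^{20-\nu/4+O(L)}$. So $M^\vee$ contains a copy of $R/J$ with $\mm^4\subset J\subsetneq\mm^3$. This module is small, of length $10+d$, and $\ft=\operatorname{gr}J$ is a test module of type (ii). By \eqref{def-h} and (B2),
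\[
|\Tor_1(R/J,M)|-2|M/JM|=h(R/J,M^\vee)\gtrsim2\nu(10+d).
\]
Since $|M/JM|\approx15\nu$ and $\Tor_1(R/J,M)\subset J\otimes M$, we get $|J\otimes M|\gtrsim(50+2d)\nu$. Finally $|J\otimes M|\approx|J\otimes N|\le|\ft\otimes G|$, because $\ft\otimes G$ maps onto the graded module associated with the product filtration of $J\otimes N$. This proves \eqref{eq-test}.

(b) \emph{(Inequality \eqref{eq-test} is rare.)}
Fix $\ft$ and the integers $a,b,c,\gamma$. Let $\mathcal X$ be the space of matrices over $k$ with $\beta+\gamma$ rows and $9a$ columns. For $X\in\mathcal X$, read the first $3a$ entries of each of the first $\beta$ rows as an element of $A_1^a$. Read the last $6a$ entries of each other row as an element of $A_2^a$. Let $G_X$ be the quotient of $(A/A_{\ge3})^a$ by these elements.

The number $\psi(X)=|\ft\otimes G_X|$ is the dimension of the cokernel of a map
\[
(\ft/A_{\ge3}\ft)^{\beta+\gamma}\to(\ft/A_{\ge3}\ft)^a
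\]
which depends linearly on $X$. Adding a matrix of rank one to $X$ changes $\psi(X)$ by $O(1)$.

Take the direct sum of as many copies of the module of Lemma~\ref{lem-example} as the numbers $a,\beta,\gamma$ allow. Complete it with $O(L)$ further generators and $O(L)$ zero relations. This gives $X_0\in\mathcal X$ with $\psi(X_0)\lesssim(\lambda(\ft)-\frac12)\nu$. The set $\{\psi\le\psi(X_0)\}$ contains the non-vanishing set of a minor of size $O(n)$ which is non-zero at $X_0$. A non-zero polynomial function of degree $e$ over $\FF_q$ is non-zero with probability at least $q^{-e}$. So this set has density at least $q^{-O(n)}$.

For small $\delta$, its rank distance from the set $\{\psi\ge(\lambda(\ft)-\frac14)\nu\}$ is at least an absolute positive constant times $n$. By Lemma~\ref{lem-conc}, the latter set has density at most $q^{-c_1n^2}$ for large $n$, where $c_1>0$ does not depend on $\delta$.

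(c) \emph{(Conclusion.)}
A given pair $(U_1,U_2)$ with the chosen numerical invariants comes from a proportion
\[
\#\GL_\beta(k)\,\#\GL_\gamma(k)\,q^{\gamma(3\beta-\zeta)-3a\beta-6a\gamma}=q^{-\beta b-\gamma c+O(1)}
\]
of the matrices $X$. By (b) and \eqref{eq-pair}, the modules $N$ satisfying \eqref{eq-test} have mass at most $q$ to the power
\[
\beta b+\gamma c+\beta c-a(b+c)-a^2-c_1n^2+O(1)=Q(a,b,c)+\zeta c-c_1n^2+O(1).
\]
This is at most $n^2/15-c_1n^2+O(Ln)$. We recover $M$ from $N$ by $O(L)$ extensions by $k$, which costs a factor $q^{O(Ln)}$. There are $n^{O(1)}q^{O(1)}$ choices of $\ft,a,b,c,\gamma$. The proposition follows when $\delta$ is small enough.
\end{proof}

\subsection{Proof of Theorem \ref{th-local}}\label{ssec-local}

Let $S_n$ be the mass of $\mathcal S_n$. Propositions \ref{prop-bal} and~\ref{prop-three} show that for large $n$ and every $\mu\ge2n/15$,
\begin{equation}\label{eq-rec}
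0\le Z_n-S_n\le q^{n^2/15-\delta n^2}+q^{-\delta n/2}\max_{|j|\le20}q^{-j\mu}Z_{n+j}.
\end{equation}

Let $0<\eta\le1$ and $f(m)=m^2/15+\eta m^3$. By \eqref{eq-trivial}, the sequence $q^{-f(m)}Z_m$ tends to $0$. Let it attain its maximum at $m=n$. Since $Z_0=1$, this maximum is at least $1$, and \eqref{eq-trivial} gives $\eta n\le3$. Take $\mu=f'(n)\ge2n/15$. For $|j|\le20$ we have $f(n+j)\le f(n)+j\mu+O(1)$, and hence
\[
q^{-j\mu}Z_{n+j}\le q^{O(1)}Z_n .
\]
If $n$ exceeds a suitable absolute constant, then \eqref{eq-rec} and Lemma~\ref{lem-main} give $Z_n\le O(q^{n^2/15})+Z_n/2$. If it does not, then $Z_n\le q^{O(1)}$. In both cases the maximum is at most $q^{O(1)}$, uniformly in $\eta$. Letting $\eta\to0$, we obtain
\[
Z_m\le q^{m^2/15+O(1)}\qquad\text{for all }m .
\]

Now apply \eqref{eq-rec} to an arbitrary large $n$, with $\mu=2n/15$. The bound just proved gives
\begin{equation}\label{eq-final}
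0\le Z_n-S_n\le q^{n^2/15-\delta n/2+O(1)}.
\end{equation}
Since $\Phi_n(q)\ge q^{n^2/15-O(1)}$, Lemma~\ref{lem-main} completes the proof. \qed

\subsection{Proof of Theorems \ref{th-torus} and \ref{th-layers}}

Let $B=\Lambda[z^{\pm1}]$. It has $(q-1)^3$ maximal ideals of degree one. So Theorem~\ref{th-torus} follows from \eqref{eq-unweight} and Proposition~\ref{prop-global}.

By \eqref{eq-unweight}, restriction to $\Lambda$ takes the mass of $B$-modules to the counting measure on classes of $\Lambda$-modules. By Proposition~\ref{prop-global} and \eqref{eq-final}, we may restrict attention to modules $M\in\mathcal S_n$ over the local ring $R$ of $B$ at a point of degree one. Choose local coordinates $x,y,z$ such that $x,y$ generate the corresponding maximal ideal $\mathfrak n$ of $\Lambda$.

By Nakayama's lemma, $\mathfrak nM=\mm M$ if and only if $xk^a+yk^a$ maps onto $A_1^a/U_1$. This fails for a proportion $O(q^{b-2a})=O(q^{-\nu/2})$ of the subspaces $U_1$. When it holds, $\mathfrak n^iM=\mm^iM$ for all $i$, so the radical layers over $\Lambda$ and over $R$ agree. Theorem~\ref{th-layers} now follows from Lemma~\ref{lem-main}. \qed

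\section{Growth and leading coefficients}\label{sec-growth}

(a) Fix $q$. By Theorem~\ref{th-torus}, the sequence $q^{-n^2/15}I_n(q)$ converges exponentially fast along each residue class modulo $15$. When $15$ divides $n$, its limit is
\[
q^3\Bigl(\sum_{u,v\in\ZZ}q^{-(u^2+uv+4v^2)}\Bigr)\prod_{i\ge2}(1-q^{-i})^{-3}
=q^3+2q^2+3q+9+21q^{-1}+\cdots .
\]
By Theorem~\ref{th-layers}, the layer dimensions of a random module differ from $(4n/15,7n/15,4n/15)$ by amounts which are bounded in probability.

(b) Fix a large $n$ and let $q$ vary. Prasad, Singla and Spallone \cite{PSS} conjectured that the number of classes of $n$-dimensional $\FF_q[x,y]$-modules is a polynomial in $q$ with non-negative coefficients. Our estimates are uniform in $q$. So if this number is a polynomial, Theorem~\ref{th-appl}(b) shows that its degree is $3+n^2/15-e_n$, with $e_n$ as in Table~\ref{table}. Its $\lfloor\varepsilon n\rfloor$ highest coefficients are then the first coefficients of the series
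\[
t^{-e_n}\vartheta_n(t)\,(1-t)\prod_{i\ge1}(1-t^i)^{-3},
\]
and these are non-negative.

(c) Our method does not decide whether these numbers are polynomials in $q$. Nor does it count the ideals of given codimension in three variables, since cyclic modules carry a negligible part of the mass. We have not computed values for $\varepsilon$ and $n_0$.

\appendix

\section{Ten points in the plane and the rank metric}\label{app}

\begin{lemma}\label{lem-example}
For every test module $\ft$ there are a positive integer $m=O(1)$ and a quotient $G_0$ of $(A/A_{\ge3})^{4m}$ by $5m$ linear and $5m$ quadratic relations such that
\[
|\ft\otimes_AG_0|\le\bigl(\lambda(\ft)-\tfrac12\bigr)m .
\]
\end{lemma}

\begin{proof}
Restriction of scalars from a finite extension of $k$ multiplies both $m$ and $|\ft\otimes G_0|$ by the degree. So we may assume that $k$ is larger than any given absolute constant. The general choices below ask for the non-vanishing of polynomials of bounded degree, and can therefore be made over $k$.

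Let $\Gamma$ be a set of ten rational points of the projective plane lying on no cubic. Its ideal has a resolution $0\to A(-5)^4\to A(-4)^5\to I_\Gamma\to0$ (see \cite[Chapter 3]{Ei}). Dualizing and shifting gives an exact sequence
\[
0\to A(-5)\xrightarrow{\ \phi\ }A(-1)^5\xrightarrow{\ D\ }A^4\to W\to0,
\]
where the entries of $\phi$ are quartics generating $I_\Gamma$. Choose coordinate vectors for the ten points. By local duality, $W_j$ is the orthogonal complement in $k^{10}$ of the evaluations of the forms of degree $2-j$, and forms act by pointwise multiplication. Thus $W_0$ and $W_1$ have dimensions $4$ and $7$, the space $W_2$ is the hyperplane of vectors with sum zero, and $W_j=k^{10}$ for $j\ge3$.

For a $5$-dimensional subspace $U\subset W_2$ put $G_0=W/(U+W_{\ge3})$. This module has the required form with $m=1$.

If $\ft=A/(f)$, choose $\Gamma$ off the conic $f=0$, and choose $U$ not containing $fW_0$. Then $|\ft\otimes G_0|\le14$.

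Now let $\ft=J_3\oplus A_{\ge4}$. Choose $U$ containing a vector $u_0$ with no zero coordinate, and a vector $u_1$ such that the coordinates of $u_1/u_0$ are distinct. The module $\ft\otimes W$ is the cokernel of $D\colon\ft(-1)^5\to\ft^4$. It has dimension $4(10-d)$ in degree $3$ and $60-5(10-d)$ in degree $4$, and it equals $W_j$ in degree $j\ge5$. As $A_{j-2}u_0=k^{10}$ for $j\ge6$, we get
\[
|\ft\otimes G_0|\le50+d+\dim(k^{10}/J_3U).
\]

Suppose $d\le9$. Choose $\Gamma$ off the curve defined by some non-zero element of $J_3$. Evaluation identifies $J_3$ with a proper subspace of the algebra $k^{10}$ which contains a unit. It is not stable under $u_1/u_0$, since this element generates the algebra. Hence $\dim J_3U>10-d$, and $|\ft\otimes G_0|\le49+2d$.

For $d=10$ we take $m=2$. Choose a second configuration $\Gamma'$, with data $D',W',U'$ as above, on which neither $x$ nor the first entry of $\phi$ has a zero. Let $E$ be the $4\times5$ matrix whose only non-zero entry is $x$, in position $(1,1)$. Let $W''$ be the cokernel of
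\[
\begin{pmatrix}D'&E\\0&D\end{pmatrix}\colon A(-1)^{10}\to A^8 .
\]
The image of $E\phi$ in $W'$ is non-zero. So the kernel of this block matrix has dimension one in degree $5$, and $\dim W''_5=168-150+1=19$. There is an exact sequence $W'\to W''\to W\to0$. Take as quadratic relations the image of a basis of $U'$ and lifts of a basis of $U$. They generate $W''$ in all degrees $\ge6$. The resulting module $G_0$ satisfies
\[
|A_{\ge4}\otimes G_0|\le120+19=2\bigl(70-\tfrac12\bigr).\qedhere
\]
\end{proof}

The last lemma is an instance of the polynomial method for bounding distances by eigenvalues \cite{CFM}.

\begin{lemma}\label{lem-conc}
Let $\mathcal A,\mathcal B$ be subsets of densities $\alpha,\alpha'$ of the space of matrices of a given size over $\FF_q$. Let $t\ge0$ be an integer such that $\rk(X-Y)>t$ for all $X\in\mathcal A$ and $Y\in\mathcal B$. Then $\alpha\alpha'\le16\,q^{-t(t+1)}$.
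\end{lemma}

\begin{proof}
Let $T$ be the operator which averages a function over the translations by $uv^{\mathsf T}$, with $u$ and $v$ uniformly distributed column vectors. The additive character defined by a matrix of rank $r$ is an eigenfunction of $T$ with eigenvalue $q^{-r}$. The operator
\[
T'=\prod_{i=1}^t\frac{T-q^{-i}}{1-q^{-i}}
\]
fixes the constants. On their orthogonal complement its norm is at most
\[
\prod_{i=1}^t\frac{q^{-i}}{1-q^{-i}}\le4\,q^{-t(t+1)/2}.
\]
It involves only translations by matrices of rank at most $t$. Therefore
\[
0=\langle T'1_{\mathcal A},1_{\mathcal B}\rangle\ge\alpha\alpha'-4\,q^{-t(t+1)/2}\sqrt{\alpha\alpha'} .\qedhere
\]
\end{proof}

\end{document}
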